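\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\U}{\mathcal U}
\newcommand{\Ex}{\mathbb E}
\newcommand{\T}{\tau}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\nn}{\mathsf n}
\newcommand{\NN}{\mathsf N}
\newcommand{\Sc}{\mathcal S_c}
\newcommand{\Sr}{\mathcal S_r}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title[Khintchine inequalities and factorization in measure]{Noncommutative Khintchine inequalities and Nikishin factorization: the case $\mathbf{p=0}$}
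\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\M$ be a finite von Neumann algebra and let $L_0(\M)$ be the algebra of operators affiliated with $\M$, with the topology of convergence in measure.

We prove the noncommutative Khintchine inequalities in $L_0(\M)$. In particular, a Rademacher series $\sum_k\e_kx_k$ converges in measure if and only if $x_k=a_k+b_k$, where $\sum_ka_k^*a_k$ and $\sum_kb_kb_k^*$ converge in measure.

We also prove the noncommutative Nikishin--Maurey theorem: if $X$ is a quasi-Banach space of type $p$, then every continuous linear map $T:X\to L_0(\M)$ has the form
\[
Tu=\alpha S(u)+S(u)\alpha,
\]
where $\alpha\in L_0(\M)$ and $S$ is bounded from $X$ into $L_{p,\infty}(\M)$, and into $L_2(\M)$ when $p=2$. The proofs rest on two monotone fixed point equations.

Among the consequences are Khintchine constants of optimal order as $p\to0$, a three series theorem for sequences that are independent over a subalgebra, and Stein's continuity principle for invariant linear maps.
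\end{abstract}

\maketitle

\section{Introduction}

Several basic theorems of probability and harmonic analysis take their final form in the space $L_0$ of all measurable functions. They say that a hypothesis on convergence in measure improves by itself to an estimate in $L_2$ or in weak $L_p$, once a set of small measure is discarded. The noncommutative theory has approached this endpoint in stages. The Khintchine inequalities in noncommutative $L_p$-spaces are due to Lust-Piquard \cite{LP} for $1<p<\infty$ and to Lust-Piquard and Pisier \cite{LPP} for $p=1$. They are the model for the martingale Hardy spaces of Pisier and Xu \cite{PX}. Below $p=1$ duality is lost, and the Khintchine inequalities were obtained much later by Pisier and Ricard \cite{PR}, following \cite{Pi}. For column martingale Hardy spaces, Randrianantoanina \cite{Ran} extended the interpolation theory of \cite{BCPY} to all $p>0$ by estimating $K$-functionals. The subject of this article is the remaining exponent $p=0$.

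We first recall the classical picture. Let $(\e_k)$ be a Rademacher sequence and let $(f_k)$ be measurable functions on a separate probability space. Then
\begin{equation}\label{c1}
\sum_k\e_kf_k\ \text{converges in measure}\iff\sum_k|f_k|^2<\infty\ \text{a.e.}
\end{equation}
If the $f_k$ are independent, then by the theorems of Kolmogorov and L\'evy this is equivalent to almost sure convergence, and also to
\begin{equation}\label{c2}
\sum_k\int\min\{1,|f_k|^2\}<\infty.
\end{equation}
We refer to \cite{KW} for both facts. Finally, let $X$ be a space of type $p$ and let $T:X\to L_0$ be linear and continuous. By the theorems of Nikishin \cite{Ni} and Maurey \cite{Ma}, there are sets $\Omega'$ of measure arbitrarily close to $1$ such that
\begin{equation}\label{c3}
u\mapsto\chi_{\Omega'}\,Tu\quad\text{is bounded from $X$ into $L_{p,\infty}$ (into $L_2$ if $p=2$)}.
\end{equation}

The known noncommutative counterparts require moments. The Khintchine inequalities of \cite{PR} were extended by Cadilhac \cite{Cad1,Cad2} to large classes of interpolation spaces of $L_p$-spaces with $p>0$. Limit theorems for sequences independent over the scalars go back to Batty \cite{Ba}. For independence over a subalgebra there are the Rosenthal inequalities of Junge and Xu \cite{JX}; see also \cite{JSZ}. Concerning \eqref{c3}, factorization theorems for maps from a Hilbert space into $L_r(\M)$ appear in \cite{LPX} and, for $0<r<1$, in \cite{PR}. Junge and Parcet \cite{JP} proved the related theorem of Rosenthal on subspaces of $L_r(\M)$ for $r\geq1$. We know of no previous version of \eqref{c1} or \eqref{c3} in $L_0(\M)$, nor of \eqref{c2} with operator coefficients.

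We prove all three statements for an arbitrary finite von Neumann algebra. The estimate behind \eqref{c1} is
\begin{equation}\label{intro-main}
\Ex\,\T\Big(\min\Big\{\one,\Big|\sum_k\e_kx_k\Big|^2\Big\}\Big)\approx\inf_e\Big\{\T(\one-e)+\sum_k\|ex_ke\|_2^2\Big\},
\end{equation}
where $e$ runs over the projections of $\M$ and the constants are absolute. It says that Rademacher sums are $K$-closed with respect to the pair formed by the rank and the $L_2$-norm. It leads to a single decomposition into a column and a row which is optimal for all $2$-concave moments at once (Theorem~\ref{main} and Corollary~\ref{moments}). This contains the Khintchine inequalities of \cite{LP,LPP,PR} for $0<p\leq2$, with constants of the optimal order $C^{1/p}$. The analogues of \eqref{c1} and \eqref{c2} are Corollary~\ref{series} and Theorem~\ref{three}. The analogue of \eqref{c3} is Theorem~\ref{nikishin}.

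Our method uses neither extrapolation nor iterated factorization. We multiply the $x_k$ on both sides by two positive contractions which solve a fixed point equation. The new sequence has bounded row and column sums, so that a fourth moment computation applies to it. The same equation shows that the contractions are small only on a projection of small trace. The idea comes from operator scaling \cite{Gu} and from the Dyson equation of free probability \cite{HRS}. For the rank of matrices, the counterpart of \eqref{intro-main} goes back to Flanders \cite{Fl} and to Fortin and Reutenauer \cite{FR}.

Factorization presents a second difficulty. The classical proofs average or take weak limits of characteristic functions, whereas an average of compressions $x\mapsto exe$ is no longer a compression. We show that such averages and limits always dominate a single compression (Proposition~\ref{descent}). For this we use a one-sided equation, which is a regularized form of those of Tyler \cite{Ty} and Forster \cite{Fo}.

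Section~2 contains the notation and the two fixed point arguments. In Section~3 we prove the Khintchine inequalities, their version for independent sequences, and the factorization theorem. Section~4 gives applications to series, to invariant maps and to subspaces of $L_0(\M)$. It ends with an example showing that the estimates of \cite{Ran} for adapted sequences do not extend to $p=0$.

\section{Definitions and preliminary results}

The letter $C$ stands for an absolute constant whose value may change from line to line. We write $A\approx B$ when $A\leq CB$ and $B\leq CA$.

\subsection{Measurable operators}
Let $\M$ be a von Neumann algebra with a faithful normal tracial state $\T$. Every closed densely defined operator affiliated with $\M$ is $\T$-measurable. These operators form a complete topological $*$-algebra $L_0(\M)$ for convergence in measure. We write $\mu(x)$ for the generalized singular value function of $x$, and refer to \cite{FK} for its properties. The space $L_{p,\infty}(\M)$ is defined by the quasi-norm $\sup_{\lambda>0}\lambda\,\T(\chi_{(\lambda,\infty)}(|x|))^{1/p}$.

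For a projection $e$ we put $e^\perp=\one-e$. Recall that $\T((\bigwedge_je_j)^\perp)\leq\sum_j\T(e_j^\perp)$. The \emph{rank} $\rk(x)$ is the trace of the support of $|x|$. It is subadditive, and
\begin{equation}\label{rank}
\rk(x-exe)\leq2\T(e^\perp).
\end{equation}
Every $x\in L_0(\M)$ differs from its bounded truncations $x\chi_{[0,R]}(|x|)$ by operators whose rank tends to $0$ as $R\to\infty$.

For a finite sequence $x=(x_k)$ in $L_0(\M)$, set
\[
G(x)=\sum_k\e_kx_k,\qquad\Sc(x)=\Big(\sum_kx_k^*x_k\Big)^{1/2},\qquad\Sr(x)=\Big(\sum_kx_kx_k^*\Big)^{1/2}.
\]
Here $(\e_k)$ is a Rademacher sequence on a probability space $\Omega$ with expectation $\Ex$. Convergence in measure of a series $\sum_k\e_kx_k$ refers to $L_\infty(\Omega)\overline\otimes\M$.

We measure size in $L_0(\M)$ with the operator monotone function $\gamma(t)=t/(1+t)$. Put
\[
\nn(x)=\gamma(x^*x),\qquad\NN(x)=\T(\nn(x))=\int_0^1\gamma\big(\mu_t(x)^2\big)\,dt.
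\]
The next lemma follows at once from the inequalities $\mu(uxv)\leq\|u\|\|v\|\mu(x)$ and $\mu_{s+t}(x+y)\leq\mu_s(x)+\mu_t(y)$, together with $\gamma(t)\leq\min\{1,t\}\leq2\gamma(t)$.

\begin{lemma}\label{basic}
Let $x,y\in L_0(\M)$ and $u,v\in\M$.
\begin{enumerate}[{\rm(i)}]
\item $\NN(x^*)=\NN(x)$ and $\NN(uxv)\leq\max\{1,\|u\|\|v\|\}^2\,\NN(x)$.
\item $\NN(x+y)\leq\NN(x)+\rk(y)$, and $\NN(x)\leq\|x\|_r^r$ for $0<r\leq2$.
\item If $x'=x\chi_{[0,1]}(|x|)$ and $x''=x-x'$, then $\|x'\|_2^2+\rk(x'')\leq2\NN(x)$. Consequently, $\NN(x+y)\leq4\NN(x)+4\NN(y)$.
\item $\NN(x/\lambda)\uparrow\rk(x)$ as $\lambda\downarrow0$, and $\lambda^2\NN(x/\lambda)\uparrow\|x\|_2^2$ as $\lambda\uparrow\infty$.
\item $\NN$ is continuous on $L_0(\M)$, and $x_i\to0$ in measure if and only if $\NN(x_i)\to0$.
\end{enumerate}
\end{lemma}

By (ii) and (iii), $\NN(x/\lambda)$ is equivalent to the $K$-functional
\[
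\inf\big\{\rk(x'')+\lambda^{-2}\|x'\|_2^2:\ x=x'+x''\big\}.
\]

\subsection{Compressions}
We pass from contractions to projections as follows. If $a,b$ are positive contractions and $e=\chi_{[1/2,1]}(a)\wedge\chi_{[1/2,1]}(b)$, then for every $x\in L_0(\M)$,
\begin{equation}\label{round}
\T(e^\perp)\leq2\T(\one-a)+2\T(\one-b),\qquad\mu(exe)\leq2\mu\big(a^{1/2}xb^{1/2}\big).
\end{equation}

The following inequality bounds what is lost in a compression. Its point is that the error terms involve only the bounded operators $\nn(x)$ and $\nn(x^*)$, however large $x$ may be.

\begin{lemma}\label{compress}
If $x\in L_0(\M)$ and $a\in\M$ is a positive contraction, then
\[
\NN(x)\leq\NN\big(a^{1/2}xa^{1/2}\big)+\T\big((\one-a)(\nn(x)+\nn(x^*))\big).
\]
\end{lemma}

\begin{proof}
By truncation, we may take $x$ bounded. Hansen's inequality \cite{Ha} states that $v^*\gamma(h)v\leq\gamma(v^*hv)$ for $h\geq0$ and $\|v\|\leq1$. With $h=x^*x$ it gives
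\[
\NN(xa^{1/2})\geq\T(a\,\nn(x))=\NN(x)-\T\big((\one-a)\nn(x)\big).
\]
With $h=xax^*$ it gives
\[
\NN(a^{1/2}xa^{1/2})\geq\T\big(a\,\gamma(xax^*)\big)=\NN(xa^{1/2})-\T\big((\one-a)\gamma(xax^*)\big).
\]
Finally, $\gamma(xax^*)\leq\nn(x^*)$ by operator monotonicity.
\end{proof}

Columns and rows will be produced by triangular truncation, as in \cite{Ran07}. Let $(e_j)_{j\geq0}$ be projections increasing to $\one$, and put $e_{-1}=0$ and $p_j=e_j-e_{j-1}$. For $x\in L_0(\M)$, define
\[
x^+=\sum_{j\geq0}e_jxp_j,\qquad x^-=\sum_{j\geq0}p_jxe_{j-1}.
\]
Both series converge in measure, because their tails have small rank. Their partial sums add up to $e_jxe_j$, so $x=x^++x^-$. The operators $x^+e_j$ and $e_jx^-$ are made of complementary blocks $p_ixp_l$ of $e_jxe_j$. Hence
\[
\|x^+e_j\|_2^2+\|e_jx^-\|_2^2=\|e_jxe_j\|_2^2.
\]
Using Lemma~\ref{basic}(ii), we obtain for every finite sequence $x=(x_k)$, every $j$ and every $\lambda>0$,
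\begin{equation}\label{triangle}
\NN\big(\Sc(x^+)/\lambda\big)+\NN\big(\Sr(x^-)/\lambda\big)\leq2\T(e_j^\perp)+\lambda^{-2}\sum_k\|e_jx_ke_j\|_2^2.
\end{equation}

\subsection{Two fixed point equations}
Subalgebras are always unital. The first equation rescales a given sequence.

\begin{lemma}\label{scaling}
Let $\D$ be a von Neumann subalgebra of $\M$ with trace preserving conditional expectation $\E$. Let $x_1,\dots,x_n\in\M$ and $c>0$. There are positive contractions $a,b\in\D$ such that the operators $z_k=a^{1/2}x_kb^{1/2}$ satisfy
\[
c\sum_k\E\big(\nn(z_k^*)\big)=\one-a,\qquad c\sum_k\E\big(\nn(z_k)\big)=\one-b.
\]
\end{lemma}

\begin{proof}
Let $\delta=(1+c\sum_k\|x_k\|^2)^{-1}$ and $I=\{a\in\D:\delta\one\leq a\leq\one\}$. For $a,b\in I$, define
\begin{align*}
P(a,b)&=\Big(\one+c\sum_k\E\big(x_k(b^{-1}+x_k^*ax_k)^{-1}x_k^*\big)\Big)^{-1},\\
Q(a,b)&=\Big(\one+c\sum_k\E\big(x_k^*(a^{-1}+x_kbx_k^*)^{-1}x_k\big)\Big)^{-1}.
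\end{align*}
The inner inverses are contractions, so $P$ and $Q$ take values in $I$. Inversion reverses order. Hence $P$ is increasing in $a$ and decreasing in $b$, while $Q$ is decreasing in $a$ and increasing in $b$.

Start from $(a_0,b_0)=(\one,\delta\one)$ and set $a_{j+1}=P(a_j,b_j)$ and $b_{j+1}=Q(a_j,b_j)$. By induction, $(a_j)$ decreases and $(b_j)$ increases. They converge in $L_2(\D)$ to some $a,b\in I$. The maps $P,Q$ are continuous on $I\times I$ for the $L_2$-norm, so $a=P(a,b)$ and $b=Q(a,b)$. Now
\[
a^{1/2}x_k(b^{-1}+x_k^*ax_k)^{-1}x_k^*a^{1/2}=z_k(\one+z_k^*z_k)^{-1}z_k^*=\nn(z_k^*).
\]
Multiplying $a^{-1}=P(a,b)^{-1}$ by $a^{1/2}$ on both sides gives the first identity. The second is obtained in the same way.
\end{proof}

The second equation provides our substitute for convexity and weak compactness. An \emph{extension} of $\M$ is a von Neumann algebra containing $\M$, with a faithful normal tracial state which extends $\T$ and is again denoted by $\T$.

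\begin{proposition}\label{descent}
Let $(e_i)$ be projections in extensions $\N_i$ of $\M$, and let $\U$ be an ultrafilter on the index set. There is a projection $q\in\M$ such that
\[
\T(q^\perp)\leq16\lim_{\U}\T(e_i^\perp)\quad\text{and}\quad\NN(qyq)\leq8\lim_{\U}\NN(e_iye_i)\quad\text{for all }y\in L_0(\M).
\]
\end{proposition}

\begin{proof}
The tracial ultraproduct $\N$ of the $\N_i$ is an extension of $\M$. Let $e\in\N$ be the class of $(e_i)$. Then $\T(e^\perp)=\lim_\U\T(e_i^\perp)$, and $\NN(eye)=\lim_\U\NN(e_iye_i)$ for $y\in\M$. By truncation and Lemma~\ref{basic}(ii), the latter identity holds for all $y\in L_0(\M)$.

Let $\E:\N\to\M$ be the trace preserving conditional expectation. For $t>0$ and a positive contraction $a\in\M$, put
\[
\Theta_t(a)=\Big(\one+4\,\E\big(e^\perp(t\one+e^\perp ae^\perp)^{-1}e^\perp\big)\Big)^{-1}.
\]
This is increasing in both $a$ and $t$, and $(1+4/t)^{-1}\one\leq\Theta_t(a)\leq\one$. The iterates of $\Theta_t$ starting at $\one$ therefore decrease to an invertible fixed point $a_t$, and $a_t$ is increasing in $t$. Put $h=t^{-1}a_t^{1/2}e^\perp a_t^{1/2}$. As in Lemma~\ref{scaling}, the fixed point equation reads
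\begin{equation}\label{tyler}
4\,\E(\gamma(h))=\one-a_t.
\end{equation}
Since $\rk(h)\leq\T(e^\perp)$, we get $\T(\one-a_t)\leq4\T(e^\perp)$.

Let $y\in L_0(\M)$ and $y_t=a_t^{1/2}ya_t^{1/2}$. We apply Lemma~\ref{compress} in $\N$ with the contraction $w=\one-\gamma(h)=(\one+h)^{-1}$. The operators $\nn(y_t)$ and $\nn(y_t^*)$ belong to $\M$, and $\E(\one-w)\leq\frac14\one$ by \eqref{tyler}. The error term is thus at most $\frac12\NN(y_t)$, so that
\[
\NN(y_t)\leq2\NN\big(w^{1/2}y_tw^{1/2}\big).
\]
Moreover,
\[
a_t^{1/2}wa_t^{1/2}=(a_t^{-1}+t^{-1}e^\perp)^{-1}\leq d_t^2,\qquad\text{where }d_t=(\one+t^{-1}e^\perp)^{-1/2}.
\]
Hence $w^{1/2}a_t^{1/2}=vd_t$ for a contraction $v$, and $\NN(y_t)\leq2\NN(d_tyd_t)$.

Let $a$ be the decreasing limit of $a_t$ as $t\downarrow0$. Then $\T(\one-a)\leq4\T(e^\perp)$. Since $a\leq a_t$ and $d_t\to e$ in norm,
\[
\NN(a^{1/2}ya^{1/2})\leq\liminf_{t\downarrow0}\NN(y_t)\leq2\NN(eye).
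\]
The projection $q=\chi_{[1/2,1]}(a)$ does not depend on $y$, and has the required properties by \eqref{round}.
\end{proof}

\section{Khintchine inequalities and factorization in measure}

Our first main result is the following.

\begin{theorem}\label{main}
Let $x=(x_k)$ be a finite sequence in $L_0(\M)$.
\begin{enumerate}[{\rm(i)}]
\item There is a decomposition $x=a+b$ such that for every $\lambda>0$,
\[
\NN\big(\Sc(a)/\lambda\big)+\NN\big(\Sr(b)/\lambda\big)\leq C\,\Ex\,\NN\big(G(x)/\lambda\big).
\]
\item Conversely, for every decomposition $x=a+b$ and every $\lambda>0$,
\[
\Ex\,\NN\big(G(x)/\lambda\big)\leq4\NN\big(\Sc(a)/\lambda\big)+4\NN\big(\Sr(b)/\lambda\big).
\]
\end{enumerate}
\end{theorem}

The main step is the estimate at a single level, which is \eqref{intro-main}. Define
\[
\kappa(x)=\inf\Big\{\T(e^\perp)+\sum_k\|ex_ke\|_2^2:\ e\text{ a projection in }\M\Big\}.
\]

\begin{proposition}\label{key}
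For every finite sequence $x$ in $L_0(\M)$,
\[
\tfrac12\,\Ex\,\NN(G(x))\leq\kappa(x)\leq48\,\Ex\,\NN(G(x)).
\]
\end{proposition}

\begin{proof}
By \eqref{rank} and Lemma~\ref{basic}(ii), $\NN(G(x))\leq2\T(e^\perp)+\|eG(x)e\|_2^2$. The first inequality follows by orthogonality.

For the second, choose a projection $q$ with $\T(q^\perp)$ small and all $x_kq$ bounded. Then $\kappa(x)\leq\kappa(xq)+\T(q^\perp)$ and $\NN(G(xq))\leq\NN(G(x))$. We may thus assume that $x_k\in\M$.

Apply Lemma~\ref{scaling} with $\D=\M$ and $c=2$. Since $\nn(z_k)\leq\frac12\one$, each $z_k$ is a contraction. Therefore $z_k^*z_k\leq2\nn(z_k)$ and $z_kz_k^*\leq2\nn(z_k^*)$, which gives
\[
\sum_kz_k^*z_k\leq\one,\qquad\sum_kz_kz_k^*\leq\one.
\]
Put $m=\sum_k\|z_k\|_2^2$. We have $\T(\one-a)=\T(\one-b)=2\sum_k\NN(z_k)\leq2m$, so \eqref{round} yields
\[
\kappa(x)\leq8m+4m=12m.
\]

Now let $Z=G(z)=a^{1/2}G(x)b^{1/2}$. Then $\Ex\|Z\|_2^2=m$. Expanding the fourth power according to the three pairings,
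\[
\Ex\|Z\|_4^4\leq\Big\|\sum_kz_k^*z_k\Big\|_2^2+\Big\|\sum_kz_kz_k^*\Big\|_2^2+\sum_{k,l}\big|\T\big((z_k^*z_l)^2\big)\big|\leq3m.
\]
Here the last sum is bounded by $\sum_{k,l}\|z_k^*z_l\|_2^2=\|\sum_kz_kz_k^*\|_2^2$. Since $t^2=\gamma(t)(t+t^2)$, the Cauchy--Schwarz inequality gives
\[
m^2\leq\Ex\,\NN(Z)\cdot\Ex\big(\|Z\|_2^2+\|Z\|_4^4\big)\leq4m\,\Ex\,\NN(Z).
\]
Thus $m\leq4\,\Ex\,\NN(Z)\leq4\,\Ex\,\NN(G(x))$, which completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
(i) Assume $x\neq0$. Set $\varphi(\lambda)=\Ex\,\NN(G(x)/\lambda)$ for $\lambda>0$ and $\varphi(0)=\Ex\rk(G(x))$. The function $\varphi$ is positive and continuous on $[0,\infty)$. It decreases to $0$, and $\lambda^2\varphi(\lambda)$ is increasing.

For every $\lambda\geq0$ there is a projection $q_\lambda$ such that
\begin{equation}\label{level}
\T(q_\lambda^\perp)\leq C\varphi(\lambda),\qquad\sum_k\|q_\lambda x_kq_\lambda\|_2^2\leq C\lambda^2\varphi(\lambda).
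\end{equation}
For $\lambda>0$ this is Proposition~\ref{key} applied to $x/\lambda$. For $\lambda=0$, apply Proposition~\ref{descent} to these projections along an ultrafilter converging to $0$. As $\NN(q_\lambda x_kq_\lambda)\to0$, it provides $q_0$ with $\T(q_0^\perp)\leq C\varphi(0)$ and $q_0x_kq_0=0$ for all $k$.

Choose $0=\lambda_0<\lambda_1<\cdots$ with $\varphi(\lambda_j)=2^{-j}\varphi(0)$, and let $e_j=\bigwedge_{i\geq j}q_{\lambda_i}$. Then $\lambda_j\to\infty$ and $e_j\uparrow\one$. Moreover, $e_j$ satisfies \eqref{level} at $\lambda_j$ with a doubled constant. Put $a=x^+$ and $b=x^-$, relative to $(e_j)$. If $\lambda>0$ and $\lambda_j\leq\lambda\leq\lambda_{j+1}$, then $\varphi(\lambda_j)\leq2\varphi(\lambda)$, and \eqref{triangle} gives
\[
\NN\big(\Sc(a)/\lambda\big)+\NN\big(\Sr(b)/\lambda\big)\leq C\big(1+\lambda_j^2/\lambda^2\big)\varphi(\lambda_j)\leq C\varphi(\lambda).
\]

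(ii) We may take $\lambda=1$. Let $f=\chi_{[0,1]}(\Sc(a))$ and $e=\chi_{[0,1]}(\Sr(b))$. The operators $G(x)$ and $G(a)f+eG(b)$ differ by an operator of rank at most $\T(f^\perp)+\T(e^\perp)$. Hence
\[
\Ex\,\NN(G(x))\leq\T(f^\perp)+\T(e^\perp)+2\|\Sc(a)f\|_2^2+2\|e\Sr(b)\|_2^2,
\]
and we conclude by Lemma~\ref{basic}(iii). \qed

\begin{corollary}\label{moments}
Let $x=a+b$ be the decomposition of Theorem~\ref{main}(i). Let $\Phi:[0,\infty)\to[0,\infty)$ be nondecreasing, with $\Phi(0)=0$ and $t^{-2}\Phi(t)$ nonincreasing. Then, with absolute constants,
\[
\Ex\,\T\big(\Phi(|G(x)|)\big)\approx\T\big(\Phi(\Sc(a))\big)+\T\big(\Phi(\Sr(b))\big).
\]
Every other decomposition gives an upper bound for the left-hand side, up to an absolute constant.
\end{corollary}

\begin{proof}
The function $s\mapsto\Phi(\sqrt s)$ is within a factor $2$ of its least concave majorant. For $s>0$, the latter has the form $c_0+c_1s+\int_0^\infty\min\{1,s/\lambda^2\}\,d\nu(\lambda)$, with $c_0,c_1\geq0$ and $\nu$ a positive measure (see \cite[Section~5.4]{BL}). Consequently,
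\[
\T\big(\Phi(|y|)\big)\approx c_0\rk(y)+c_1\|y\|_2^2+\int_0^\infty\NN(y/\lambda)\,d\nu(\lambda),\qquad y\in L_0(\M).
\]
Integrate the inequalities of Theorem~\ref{main}, and use Lemma~\ref{basic}(iv) for the first two terms.
\end{proof}

\begin{remark}
For $\Phi(t)=t^p$ we obtain, uniformly in $0<p\leq2$,
\[
\Ex\|G(x)\|_p^p\approx\inf_{x=a+b}\big\{\|\Sc(a)\|_p^p+\|\Sr(b)\|_p^p\big\}.
\]
In terms of quasi-norms the constants are $C^{1/p}$. The scalar sum $\e_1+\e_2$ shows that exponential growth in $1/p$ is necessary. Both sides are homogeneous in the trace, so the equivalence extends to semifinite algebras by density of the finite corners.

Only orthonormality and the fourth moment estimate for $Z$ were used. The same proofs therefore apply to Gaussian and Steinhaus variables and to free Haar unitaries.
\end{remark}

\subsection{Independent sequences}
We now add a diagonal term, in the spirit of Rosenthal's inequality. The following notion is a pairwise form of the independence used in \cite{JX}.

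\begin{definition}
Let $\D\subset\M$ and $\E$ be as in Lemma~\ref{scaling}. A sequence $(x_k)$ in $L_0(\M)$ is \emph{independent over $\D$} if there are von Neumann subalgebras $\D\subset\A_k\subset\M$ such that $x_k\in L_0(\A_k)$ and
\[
\E(uv)=\E(u)\E(v)\qquad(u\in\A_k,\ v\in\A_l,\ k\neq l).
\]
\end{definition}

This covers classically independent random operators, with $\D$ the algebra of coefficients, as well as freeness with amalgamation over $\D$. Every sequence is independent over $\M$.

\begin{theorem}\label{rosenthal}
If the finite sequence $x$ is independent over $\D$, then
\[
\Ex\,\NN(G(x))\approx\inf\Big\{\T(e^\perp)+\sum_k\NN(ex_ke):\ e\text{ a projection in }\D\Big\}.
\]
\end{theorem}

\begin{proof}
Given $e$, split $ex_ke=x_k'+x_k''$ as in Lemma~\ref{basic}(iii). Then
\[
\Ex\,\NN(G(x))\leq2\T(e^\perp)+\sum_k\rk(x_k'')+\sum_k\|x_k'\|_2^2\leq2\T(e^\perp)+2\sum_k\NN(ex_ke).
\]

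For the converse, we may truncate each $x_k$ inside $L_0(\A_k)$, since this changes both sides by at most the sum of the ranks removed. So let $x_k\in\A_k$. Apply Lemma~\ref{scaling} with $c=1$, and note that $z_k\in\A_k$. Put
\[
R=\sum_k\nn(z_k),\qquad L=\sum_k\nn(z_k^*),\qquad m=\sum_k\NN(z_k).
\]
Then $\T(\one-a)=\T(\one-b)=m$. By \eqref{round}, the infimum in the statement is at most $8m$. It remains to estimate $m$.

We have $\E(R)\leq\one$ and $\nn(z_k)\leq\one$. By independence,
\[
\|R\|_2^2\leq\sum_k\|\nn(z_k)\|_2^2+\|\E(R)\|_2^2\leq2m,
\]
and likewise $\|L\|_2^2\leq2m$. Let $q$ be any projection in $\M$. Summing the inequality of Lemma~\ref{compress} over $k$,
\[
m\leq\sum_k\|qz_kq\|_2^2+\T\big(q^\perp(R+L)\big)\leq\sum_k\|qz_kq\|_2^2+\big(8m\,\T(q^\perp)\big)^{1/2}.
\]
The last term is at most $m/2+4\T(q^\perp)$, whence $m\leq8\kappa(z)$. By Proposition~\ref{key},
\[
m\leq C\,\Ex\,\NN(G(z))\leq C\,\Ex\,\NN(G(x)).\qedhere
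\]
\end{proof}

\subsection{The factorization theorem}
Let $0<p\leq2$. A quasi-Banach space $X$ has \emph{type $p$} if there is $K>0$ such that $\Ex\|\sum_k\e_ku_k\|^p\leq K^p\sum_k\|u_k\|^p$ for all finite sequences in $X$. Every Banach space has type $1$, and every $p$-Banach space has type $p$. We write $Y_p=L_{p,\infty}(\M)$ for $p<2$ and $Y_2=L_2(\M)$. Our second main result is the following.

\begin{theorem}\label{nikishin}
Let $X$ be a quasi-Banach space of type $p$, and let $T:X\to L_0(\M)$ be a continuous linear map.
\begin{enumerate}[{\rm(i)}]
\item For every $\delta>0$ there is a projection $q\in\M$ with $\T(q^\perp)\leq\delta$ such that $u\mapsto q(Tu)q$ is bounded from $X$ into $Y_p$.
\item There are a positive $\alpha\in L_0(\M)$ and a bounded linear map $S:X\to Y_p$ such that
\[
Tu=\alpha S(u)+S(u)\alpha,\qquad u\in X.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $\eta>0$. Choose $r>0$ such that $\NN(Tu)\leq\eta$ whenever $\|u\|\leq r$, and define $s$ by $K^ps^p=\eta r^p$.

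\smallskip
$\bullet$ \emph{One projection for a weighted finite family.} Let $u_k\in X$ and $c_k\geq0$ be finitely many, with $\sum_kc_k\|u_k\|^p\leq s^p$. We claim that there is a projection $e\in\M$ with
\begin{equation}\label{weighted}
\T(e^\perp)+\sum_kc_k\NN\big(e(Tu_k)e\big)\leq C_0\eta,
\end{equation}
where $C_0$ is absolute.

Repeating vectors if necessary, we may assume that $c_k\leq1$. On an auxiliary probability space $\Omega'$, let $\theta_k$ be independent $\{0,1\}$-valued variables with means $c_k$. By the type inequality and Markov's inequality, $\|\sum_k\e_k\theta_ku_k\|$ exceeds $r$ with probability at most $\eta$. Since $\NN\leq1$, the mean of $\NN(\sum_k\e_k\theta_kTu_k)$ over $\Omega\times\Omega'$ is at most $2\eta$. The operators $\theta_k\otimes Tu_k$ are independent over $\M$ in $L_\infty(\Omega')\overline\otimes\M$. Theorem~\ref{rosenthal} now gives \eqref{weighted}.

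\smallskip
$\bullet$ \emph{A random projection for a finite set.} Here we follow Maurey's separation argument \cite{Ma}. Let $F$ be a finite subset of $X\setminus\{0\}$. Consider the convex hull $\mathcal C\subset\mathbb R^F$ of the vectors
\[
\Big(\T(e^\perp)+s^p\|u\|^{-p}\,\NN\big(e(Tu)e\big)\Big)_{u\in F},
\]
where $e$ runs over the projections of $\M$. Given a probability vector $\pi$ on $F$, apply \eqref{weighted} with $c_u=\pi_us^p\|u\|^{-p}$. This produces $w\in\mathcal C$ with $\langle\pi,w\rangle\leq C_0\eta$. Hence $\mathcal C$ cannot be separated from the open convex set $\{w:\max_uw_u<2C_0\eta\}$, and so it meets this set.

A finite convex combination of projections of $\M$ can be encoded as one projection in a direct sum of copies of $\M$, with a weighted trace. This direct sum is an extension of $\M$ under the diagonal embedding. We thus obtain a projection $e_F$ in an extension of $\M$ such that
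\[
\T(e_F^\perp)\leq2C_0\eta,\qquad\NN\big(e_F(Tu)e_F\big)\leq2C_0\eta\,s^{-p}\|u\|^p\quad(u\in F).
\]

\smallskip
$\bullet$ \emph{One projection for the whole space.} Apply Proposition~\ref{descent} to $(e_F)$, along an ultrafilter refining the order filter on finite sets. We get a projection $q\in\M$ with $\T(q^\perp)\leq32C_0\eta$ and
\begin{equation}\label{modular}
\NN\big(q(Tu)q\big)\leq B\|u\|^p\qquad(u\in X),
\end{equation}
where $B=16C_0\eta s^{-p}$. Replace $u$ by $u/\lambda$. Lemma~\ref{basic}(iii) gives
\[
\T\big(\chi_{(\lambda,\infty)}(|q(Tu)q|)\big)\leq2B\lambda^{-p}\|u\|^p.
\]
If $p=2$, Lemma~\ref{basic}(iv) gives $\|q(Tu)q\|_2^2\leq B\|u\|^2$. As $\eta$ was arbitrary, (i) is proved.

\smallskip
For (ii), apply (i) with $\delta=2^{-j}$ and take infima of the tails. This yields projections $e_j\uparrow\one$ such that each map $e_jT(\cdot)e_j$ is bounded into $Y_p$. Put $p_j=e_j-e_{j-1}$, with $e_{-1}=0$. If the positive numbers $\alpha_j$ increase fast enough, the series
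\[
S(u)=\sum_{i,j\geq0}(\alpha_i+\alpha_j)^{-1}p_i(Tu)p_j
\]
converges in the quasi-Banach space of bounded maps from $X$ into $Y_p$. Let $\alpha=\sum_j\alpha_jp_j\in L_0(\M)$. Then $\alpha S(u)+S(u)\alpha$ and $Tu$ have the same compression by each $e_j$, and therefore coincide.
\end{proof}

\section{Applications to series and weak type inequalities}

We begin with the three series theorem. Recall that $y_n\to y$ \emph{bilaterally almost uniformly} if there are projections $q$, with $\T(q^\perp)$ arbitrarily small, such that $\|q(y_n-y)q\|_\infty\to0$. This implies convergence in measure. We use Cuculescu's theorem \cite{Cu} that every $L_2$-bounded martingale converges in this sense.

\begin{theorem}\label{three}
Let $(x_k)_{k\geq1}$ be independent over $\D$. The following are equivalent:
\begin{enumerate}[{\rm(i)}]
\item $\sum_k\e_kx_k$ converges in measure;
\item for every $\delta>0$ there is a projection $e\in\D$ with $\T(e^\perp)\leq\delta$ and $\sum_k\NN(ex_ke)<\infty$;
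\item $\sum_k\e_kx_k$ converges bilaterally almost uniformly in $L_\infty(\Omega)\overline\otimes\M$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (i). By the Cauchy criterion, a tail of the integers splits into consecutive finite blocks $I_j$ with $\Ex\,\NN(\sum_{k\in I_j}\e_kx_k)\leq2^{-j}$. Theorem~\ref{rosenthal} gives projections $q_j\in\D$ with
\[
\T(q_j^\perp)+\sum_{k\in I_j}\NN(q_jx_kq_j)\leq C2^{-j}.
\]
Then $e=\bigwedge_{j\geq J}q_j$ satisfies (ii) for $J$ large.

Assume (ii). The upper estimate in Theorem~\ref{rosenthal} shows that the partial sums $y_n$ are Cauchy in measure. Let $y$ be their limit. Given $e$ as in (ii), write $ex_ke=x_k'+x_k''$ as in Lemma~\ref{basic}(iii). The series $\sum_k\e_kx_k'$ is an $L_2$-bounded martingale. Since $\sum_k\rk(x_k'')<\infty$, all but finitely many $x_k''$ vanish on a common projection whose complement has trace at most $\delta$. Hence there is a projection $q\leq\one\otimes e$, whose complement has trace at most $3\delta$, such that $\|q(y_n-y_m)q\|_\infty\to0$ as $n,m\to\infty$. Balls of the operator norm are closed in measure, so $\|q(y_n-y)q\|_\infty\to0$. This is (iii), which in turn implies (i).
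\end{proof}

For arbitrary coefficients we obtain the noncommutative form of \eqref{c1}.

\begin{corollary}\label{series}
For a sequence $(x_k)_{k\geq1}$ in $L_0(\M)$, the following are equivalent:
\begin{enumerate}[{\rm(i)}]
\item $\sum_k\e_kx_k$ converges in measure;
\item for every $\delta>0$ there is a projection $e\in\M$ with $\T(e^\perp)\leq\delta$ and $\sum_k\|ex_ke\|_2^2<\infty$;
\item $x_k=a_k+b_k$, where $\sum_ka_k^*a_k$ and $\sum_kb_kb_k^*$ converge in measure.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i)$\Rightarrow$(ii), repeat the block argument above with Proposition~\ref{key}. Then decrease $e$ slightly so that the finitely many remaining terms $ex_ke$ are bounded.

If (ii) holds, taking infima gives projections $e_j\uparrow\one$ with $\sum_k\|e_jx_ke_j\|_2^2<\infty$ for each $j$. Put $a_k=x_k^+$ and $b_k=x_k^-$. Inequality \eqref{triangle}, applied to blocks $m\leq k\leq n$, shows that both series in (iii) are Cauchy in measure. Finally, (iii)$\Rightarrow$(i) follows from Theorem~\ref{main}(ii) applied to such blocks.
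\end{proof}

The next result extends Orlicz's theorem and the bounded multiplier theorem of Maurey and Pisier \cite{MP}.

\begin{corollary}
Suppose that $\sum_k\pm x_k$ converges in $L_0(\M)$ for every choice of signs. Then the conditions of Corollary~\ref{series} hold, and $\sum_kt_kx_k$ converges in $L_0(\M)$ for every bounded scalar sequence $(t_k)$.
\end{corollary}

\begin{proof}
For a finite block $I$, let $\sigma_I=\max_\pm\NN(\sum_{k\in I}\pm x_k)$. Then $\sigma_I\to0$ as $\min I\to\infty$, since otherwise we could assemble a divergent choice of signs. This gives condition (i) of Corollary~\ref{series}.

For the second assertion we may assume that $t_k\in[-1,1]$. Let $\e_k'$ be independent signs with means $t_k$. The variables $t_k-\e_k'$ are orthogonal, with $L_2$-norms at most $1$. The proof of the first inequality of Proposition~\ref{key} applies to them. Writing $t_k=\e_k'+(t_k-\e_k')$, we obtain
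\[
\NN\Big(\sum_{k\in I}t_kx_k\Big)\leq4\sigma_I+8\kappa\big((x_k)_{k\in I}\big)\leq C\sigma_I.\qedhere
\]
\end{proof}

We turn to consequences of Theorem~\ref{nikishin}. The first is the version for linear maps of Stein's continuity principle \cite{St}.

\begin{theorem}
Let a group $\Gamma$ act by linear isometries $\pi_g$ on a quasi-Banach space $X$ of type $p$, and by trace preserving automorphisms $\beta_g$ on $\M$. Assume that the only invariant elements of $\M$ are the scalars. If $T:X\to L_0(\M)$ is linear and continuous, and $T\pi_g=\beta_gT$ for all $g\in\Gamma$, then $T$ is bounded from $X$ into $Y_p$.
\end{theorem}

\begin{proof}
Choose $q$ satisfying \eqref{modular} with $\T(q^\perp)\leq1/4$. By invariance, every $\beta_g(q)$ satisfies \eqref{modular} with the same constant. For $y=Tu$, Lemma~\ref{compress} gives
\[
\NN(y)\leq B\|u\|^p+\T\big(\beta_g(q^\perp)(\nn(y)+\nn(y^*))\big),\qquad g\in\Gamma.
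\]
The element of least norm in the $L_2$-closed convex hull of $\{\beta_g(q^\perp)\}$ is invariant, so it equals $\T(q^\perp)\one$. Consequently $\NN(y)\leq B\|u\|^p+\frac12\NN(y)$. This is \eqref{modular} with $q=\one$ and constant $2B$, and we conclude as before.
\end{proof}

For example, on a quantum torus, a translation invariant linear map that is continuous from $L_1$ into $L_0$ is automatically of weak type $(1,1)$.

The second consequence should be compared with Rosenthal's theorem in \cite{JP}.

\begin{corollary}
A quasi-Banach space of type $p$ which embeds isomorphically into $L_0(\M)$ embeds isomorphically into $L_r(\M)$ for every $0<r<p$. In particular, every Banach space which embeds into $L_0(\M)$ embeds into $L_r(\M)$ for all $0<r<1$.
\end{corollary}

\begin{proof}
Let $T$ be the embedding. There is $\eta>0$ such that $\NN(Tu)\geq\eta$ whenever $\|u\|=1$. Take $q$ from Theorem~\ref{nikishin} with $\T(q^\perp)\leq\eta/4$. The map $qT(\cdot)q$ is bounded into $Y_p\subset L_r(\M)$. For $\|u\|=1$, Lemma~\ref{basic}(ii) and \eqref{rank} give $\|q(Tu)q\|_r^r\geq\NN(q(Tu)q)\geq\eta/2$.
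\end{proof}

\begin{remark}
Our decompositions make no reference to a filtration, and the corresponding theory for adapted sequences does not reach $p=0$. In \cite[Section~3]{Ran}, the $K$-functional of an adapted sequence is shown to be equivalent to that of its column square function, for suitable pairs of positive exponents. This fails for the pair formed by the rank and the $L_2$-norm.

Indeed, let $\M=\mathbb M_n$ with its normalized trace and matrix units $e_{i,l}$. Let $\M_j=\mathbb M_j\oplus\mathbb C\one_{n-j}$. For $t>n$, consider the adapted sequence
\[
x_j=\sum_{l\leq j}t^{\,j-l+1/2}e_{1,l},\qquad1\leq j\leq n.
\]
Letting $l$ run up to $n$ changes each $x_j$ by $O(t^{-1/2})$, and produces multiples of a single row vector. Hence $\NN(\Sc(x))\leq2/n$ for large $t$.

On the other hand, suppose that $x=a+b$ with $a,b$ adapted and $\|\Sc(b)\|_2<1$. All entries of $b_j$ have modulus less than $\sqrt n$, so the $(1,j)$ entry of $a_j$ is nonzero. The first row of $a_j$ vanishes beyond position $j$. These $n$ rows are therefore linearly independent, and $\rk(\Sc(a))=1$. Thus every adapted decomposition satisfies $\rk(\Sc(a))+\|\Sc(b)\|_2^2\geq1$.
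\end{remark}

\end{document}
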